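# The ensemble size needed to filter a chaotic system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the principle of assimilation in the unstable subspace for nonlinear dynamics, with no hyperbolicity assumption. Let $n_0$ be the number of nonnegative Lyapunov exponents. Under a detectability condition, the inflated ensemble transform Kalman filter with $n_0+1$ members has long-run error of the order of the noise, from any initial ensemble and in any state dimension. With nondegenerate model error, or without zero exponents, this size is sharp in the limit of small additive inflation. For a perfect model with an SRB measure, the same filter is asymptotically optimal among all estimators.

## 1. The problem and previous results

The ensemble Kalman filter estimates the state of a chaotic system from $N$ model runs, where $N$ is far below the state dimension. Trevisan and collaborators proposed that it works because only the unstable and neutral directions need to be represented (see [17]). This predicts that $n_0+1$ members suffice, that fewer do not, and that in a perfect model the rank reduction loses nothing.

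The closest results I know are the following.

* **Linear models.** Without model error, the Kalman covariance collapses onto the unstable-neutral subspace [6, 12]. With model error, Grudzien, Carrassi and Bocquet [11] bound the unfiltered stable error, assuming uniform convergence of the finite-time exponents. Cheng, Sanz-Alonso and Waniorek [8] prove time-uniform accuracy of finite ensembles for autonomous hyperbolic perfect models.
* **Uniformly hyperbolic models.** González-Tokman and Hunt [9] prove a shadowing theorem for a suitably initialized ensemble larger than the unstable dimension.
* **Dissipative nonlinear models.** Under a squeezing condition, Sanz-Alonso and Waniorek [15] bound the long-run expected error by the noise level. They use large additive inflation and $N\ge 6p$, where $p$ is the number of observed quantities.
* **Numerical evidence.** Experiments relate the minimal ensemble size for Lorenz-96 to its Lyapunov spectrum [5, 16].

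We prove the three predictions in the small-noise limit, for general ergodic statistics. No dominated splitting or control of finite-time exponents is assumed. The noise is Gaussian, so the filter can lose the signal, and the proof must show that it recovers.

## 2. Setting and results

Let $\mathcal H$ be a separable real Hilbert space, possibly finite-dimensional. We write $|\cdot|$ for vector and Hilbert–Schmidt norms, and $\|\cdot\|$ for operator norms. The signal and observations are
$$x_k=f(x_{k-1})+\varepsilon w_k,\qquad y_k=Hx_k+\varepsilon v_k .$$
Here $H:\mathcal H\to\mathbb R^p$ is bounded and linear, $0<\varepsilon\le1$, and $w_k\sim\mathcal N(0,Q)$, $v_k\sim\mathcal N(0,I)$ are independent. The perfect model is $Q=0$.

**(A1) Regularity.** The map $f$ is $C^1$ and $Df$ is uniformly continuous. The sets $f(\mathcal H)$ and $\{Df(x)z:x\in\mathcal H,\ |z|\le1\}$ are relatively compact.

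**(A2) Statistics.** There is an ergodic $f$-invariant probability $\mu$ such that, for every bounded continuous $\varphi$,
$$\lim_{\varepsilon\to0}\limsup_{n\to\infty}\Big|\frac1n\sum_{k=1}^n\mathbb E\varphi(x_k)-\mu(\varphi)\Big|=0 .$$

**(A3) Detectability.** There are $\ell\ge1$, $\gamma\in[0,1)$ and $C$ such that, for all $x,x'$,
$$|f^\ell x-f^\ell x'|\le\gamma^\ell|x-x'|+C\sum_{j=1}^{\ell}|H(f^jx-f^jx')| .$$

A special case of (A3), with $\ell=1$, is *squeezing*: for some linear map $L$,
$$|(I-LH)(fx-fx')|\le\gamma|x-x'|. \tag{S}$$

For dissipative models, (A1) is arranged by a smooth 1-Lipschitz cut-off into an absorbing ball. If $Q=0$, (A2) holds when $x_0\sim\mu$ or $x_0$ is in the basin of $\mu$. Otherwise it says that $\mu$ is the zero-noise limit.

Condition (S) holds for full observations. For frequent observations and a suitable Hilbert norm, it also holds for Lorenz-63 with its first coordinate observed, Lorenz-96 with two of every three coordinates observed, and two-dimensional Navier–Stokes with enough low modes observed [15, §2.1.3]. Condition (A3) also holds whenever the delay map is bi-Lipschitz on $f(\mathcal H)$.

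### Lyapunov exponents

Along a stationary orbit $(x_k)_{k\in\mathbb Z}$ of $f$ with marginal $\mu$, put $A_k=Df(x_{k-1})$ and $A_{j,k}=A_j\cdots A_{k+1}$. The multiplicative ergodic theorem [10] gives an equivariant splitting
$$\mathcal H=E^u_k\oplus E^c_k\oplus E^s_k$$
into positive, zero and negative exponents. The cocycle is invertible on the finite-dimensional bundle $E^{cu}=E^u\oplus E^c$, which defines $A_{j,k}$ there for $j<k$. Put
$$n_+=\dim E^u,\qquad n_0=\dim E^{cu},$$
and assume $n_0\ge1$. Let $\lambda_s\in[-\infty,0)$ be the largest negative exponent, with $\lambda_s=-\infty$ if there is none.

### The filter

Let $r=N-1\ge1$. Fix $b_1,\dots,b_N\in\mathbb R^r$ with $\sum b_i=0$ and $\sum b_ib_i^*=rI$. Every ensemble can be written as $(m+\varepsilon Zb_i)_{i\le N}$ with $Z:\mathbb R^r\to\mathcal H$. Its mean is $m$ and its sample covariance is $\varepsilon^2ZZ^*$. One cycle is
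$$
\begin{aligned}
\hat m_k&=\frac1N\sum_i f(m_{k-1}+\varepsilon Z_{k-1}b_i),\\
F_k&=\frac{\alpha}{\varepsilon r}\sum_i f(m_{k-1}+\varepsilon Z_{k-1}b_i)\,b_i^*+\delta\,\Xi_k,\\
W_k&=(I+F_k^*H^*HF_k)^{-1/2},\qquad K_k=F_kW_k^2F_k^*H^*,\\
m_k&=\hat m_k+K_k(y_k-H\hat m_k),\qquad Z_k=F_kW_k .
\end{aligned}
$$
This is the ensemble transform Kalman filter [4], with multiplicative inflation $\alpha$ and centred additive inflation $\delta\in[0,1]$. The columns of the $\Xi_k$ are independent $\mathcal N(0,\Gamma)$ vectors, with $\Gamma$ injective. Throughout, $1<\alpha<1/\gamma$. The initial signal and ensemble are arbitrary and independent of the noises.

Under (S), this is the whole algorithm. If only (A3) holds, we add a *cap*: whenever $|Z_k|>R$, rescale $Z_k$ to norm $R$. Here $R$ is any constant at least the $R_0$ of Lemma 1.

Define the long-run frequencies of accuracy
$$\underline p_{\varepsilon,\delta}(s)=\liminf_{n\to\infty}\frac1n\sum_{k=1}^n\mathbb P(|m_k-x_k|\le s\varepsilon),$$
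and $\overline p_{\varepsilon,\delta}(s)$ likewise with $\limsup$. All three theorems assume (A1)–(A3).

**Theorem 1 (sufficiency).** Let $N\ge n_0+1$. There is $\delta_0>0$ such that, for each fixed $\delta\in(0,\delta_0]$,
$$\lim_{s\to\infty}\liminf_{\varepsilon\to0}\underline p_{\varepsilon,\delta}(s)=1 .$$
The accuracy persists as the additive inflation is removed:
$$\lim_{s\to\infty}\liminf_{\delta\downarrow0}\liminf_{\varepsilon\to0}\underline p_{\varepsilon,\delta}(s)=1. \tag{1}$$

**Theorem 2 (necessity).** Fix any $s<\infty$.

(a) If $N\le n_0$ and $Q$ is injective, then $\overline p_{\varepsilon,\delta}(s)\to0$ as $(\varepsilon,\delta)\to(0,0)$. The value $\delta=0$ is allowed.

(b) If $N\le n_+$, then for every $Q$, $\lim_{\delta\downarrow0}\limsup_{\varepsilon\to0}\overline p_{\varepsilon,\delta}(s)=0$.

**Corollary.** If $Q$ is injective, or if there is no zero exponent, then (1) holds **if and only if $N\ge n_0+1$**.

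For $z\in E_0^{cu}$ and $\alpha\ge1$, put
$$\mathcal I_\alpha(z)=\sum_{j\ge0}\alpha^{-2j}|HA_{-j,0}z|^2 .$$
The form $\mathcal I_1$ is finite and positive definite on $E^u_0$ (see §3). Let $P_*$ be its inverse on $E_0^u$, a covariance of rank $n_+$. Averaging over the orbit, set
$$p_{\rm opt}(s)=\mathbb E\big[\mathcal N(0,P_*)\{|z|\le s\}\big],\qquad s>0 .$$

Write $e_k=(m_k-x_k)/\varepsilon$. A *limit law* is a weak limit point of the time-averaged laws of $(x_k,Z_k,e_k)$ as $n\to\infty$, then $\varepsilon\to0$, then $\delta\downarrow0$. We will see that it is stationary for recursion (3) below, so it extends to a two-sided process.

**Theorem 3 (alignment and optimality).** Let $N\ge n_0+1$ and $\log\alpha<-\lambda_s$.

(a) Under every limit law, the range of $Z_0$ is exactly $E_0^{cu}$. If $\Pi^\perp$ is the orthogonal projection onto $(E_0^{cu})^\perp$, then
$$\Pi^\perp e_0=-\sum_{j\ge0}\Pi^\perp A_{0,-j}w_{-j}.$$

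(b) If $Q=0$, then
$$\liminf_{\alpha\downarrow1}\liminf_{\delta\downarrow0}\liminf_{\varepsilon\to0}\underline p_{\varepsilon,\delta}(s)\ge p_{\rm opt}(s).$$

(c) Suppose $Q=0$, $\dim\mathcal H<\infty$, $f$ is a $C^2$ diffeomorphism near $\operatorname{supp}\mu$, $\mu$ is an SRB measure, and $x_0\sim\mu$. Then any estimators $\tilde m_k(y_1,\dots,y_k)$, possibly randomized and depending on $\varepsilon$, satisfy
$$\limsup_{\varepsilon\to0}\ \sup_k\ \mathbb P(|\tilde m_k-x_k|\le s\varepsilon)\le p_{\rm opt}(s).$$

Part (a) identifies the linear "free evolution" studied in [11] as the limiting error of the nonlinear filter along the stable backward Lyapunov vectors.

**Scope.** The results give no rates, no value of $\delta_0$, and no bound on the spin-up time. Accuracy is in probability, so it does not imply the expectation bound of [15]. The range $n_+<N\le n_0$ with singular $Q$ is not decided here.

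## 3. Preliminaries

### Dichotomy

Let $\Pi_k^{cu},\Pi_k^s$ be the projections of the splitting. Take $\beta>1$ with $\log\beta<-\lambda_s$. The compact cocycle $\beta A_k$ has no zero exponent, so it has a tempered exponential dichotomy [2, Proposition 3.2]. That is, there are $a>0$ and a stationary sequence $D_k\ge1$, determined by the orbit, with $\log D_k=o(|k|)$ almost surely and
$$
\begin{aligned}
\beta^{j-k}\|A_{j,k}\Pi^s_k\|&\le D_ke^{-a(j-k)} &&(j\ge k),\\
\beta^{j-k}\|A_{j,k}\Pi^{cu}_k\|&\le D_ke^{-a(k-j)} &&(j\le k).
\end{aligned}\tag{2}
$$
Since $\beta$ may be arbitrarily close to 1, $\|A_{-j,0}\Pi_0^{cu}\|$ grows subexponentially. From now on fix such a $\beta\le\alpha$.

It follows that $\mathcal I_\alpha$ is finite on $E^{cu}_0$ for $\alpha>1$. The form $\mathcal I_1$ is finite on $E_0^u$, where backward orbits decay exponentially. If $\mathcal I_\alpha(z)=0$, the derivative of (A3) gives $|z|\le\gamma^{j\ell}|A_{-j\ell,0}z|\to0$. So these forms are positive definite, and $H\ne0$.

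### Two limiting chains

Write differences of values of $f$ as integrals of $Df$. The transition map then extends jointly continuously to $\varepsilon=0$ in two ways.

In the variables $(x,m,Z)$ we obtain the *noise-free chain*. It has $x_k=f(x_{k-1})$ and
$$F_k=\alpha Df(m_{k-1})Z_{k-1}+\delta\Xi_k,\qquad m_k-x_k=(I-K_kH)(fm_{k-1}-fx_{k-1}).$$

In the variables $(x,Z,e)$ we obtain the *tangent filter*. It has $x_k=f(x_{k-1})$ and
$$F_k=\alpha A_kZ_{k-1}+\delta\Xi_k,\qquad e_k=(I-K_kH)(A_ke_{k-1}-w_k)+K_kv_k. \tag{3}$$
Its error propagator is
$$\Phi_{j,k}=(I-K_jH)A_j\cdots(I-K_{k+1}H)A_{k+1}.$$

In all cases $\|K_k\|\le|F_k|$ and $\|HZ_k\|\le1$. When the cap is inactive, direct computation gives, for $\sigma\in\mathbb R^r$ and $\xi\in\mathcal H$,
$$|\sigma|^2=|W_k\sigma|^2+|HZ_k\sigma|^2, \tag{4}$$
$$|Z_k^*\xi|^2=|F_k^*(I-K_kH)^*\xi|^2+|K_k^*\xi|^2. \tag{5}$$

**Lemma 1.** There are $\theta<1$ and $C_0$, independent of $\varepsilon$ and $\delta$, such that in all three chains
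$$|F_k|\le C_0|Z_{k-1}|+\delta|\Xi_k|,\qquad |Z_k|\le\theta|Z_{k-1}|+C_0(1+\delta|\Xi_k|). \tag{6}$$
There is also $R_0$ such that each $R\ge R_0$ admits $k_1\ge1$ with this property: in the tangent filter, if $\delta|\Xi_k|\le1$ for $1\le k\le T$, then the cap is inactive for $k_1\le k\le T$.

*Proof.* The trace of a sample covariance is a fixed multiple of the sum of squared pairwise distances. Hence, for Lipschitz $g$,
$$\Big|\frac1{\varepsilon r}\sum_i g(m+\varepsilon Zb_i)b_i^*\Big|\le\operatorname{Lip}(g)\,|Z|,$$
and this persists at $\varepsilon=0$. Taking $g=f$ bounds $F_k$. With a cap, the bound on $Z_k$ is trivial. Under (S), write $Z_k=(I-LH)F_kW_k+LHZ_k$ and take $g=(I-LH)f$. This gives (6) with $\theta=\alpha\gamma$.

For the last claim, absorb the cap factors into the contractions $W_k$. Put $M_j=Z_{k+j}W_{k+j+1}\cdots W_{k+\ell}$ for $0\le j\le\ell$. Then
$$|M_0|\le|Z_k|,\qquad |HM_j|\le\sqrt r\quad(j\ge1),\qquad M_j=\alpha^jA_{k+j,k}M_0+O(1).$$
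Applying the derivative of (A3) to the columns of $M_0$ gives $|Z_{k+\ell}|\le(\alpha\gamma)^\ell|Z_k|+C_1$, with $C_1$ independent of $R$. Take $R_0=1+C_1/(1-(\alpha\gamma)^\ell)$. Then $|Z_k|<R$ after a bounded number of steps. ∎

Without a cap, set $k_1=1$. We record three consequences.

*Moments.* Let $S_k=C_0\sum_{i\ge0}\theta^i(1+|\Xi_{k-i}|)$ and $\bar z=\mathbb ES_0$. Then $|Z_k|\le\theta^k|Z_0|+S_k$. Under any stationary law, $|Z_k|\le S_k$, so all moments of $Z_k$ are uniformly bounded.

*Growth.* Put $Y_k=1+|Z_{k-1}|+|\Xi_k|+|v_k|+|w_k|$. With constants independent of $\varepsilon$, $\delta$ and $T$,
$$
\begin{gathered}
\|\Phi_{k,k-1}\|\le CY_k,\qquad |m_k-x_k|+\varepsilon\le CY_k^2\,(|m_{k-1}-x_{k-1}|+\varepsilon),\\
\Big\|\sum_{k=1}^TY_k\Big\|_{L^2}\le C(T+|Z_0|)\quad\text{for a deterministic start.}
\end{gathered}\tag{7}
$$

*Compactness.* By (A1), one step sends bounded $Z$ and a compact set of noises into a compact set of $(x,m,Z)$. If $e$ is also bounded, the same holds for $(x,Z,e)$. These compact sets do not depend on $\varepsilon$ or $\delta$.

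Thus the time-averaged laws are tight. Their limit points form a set $\mathcal S_{\varepsilon,\delta}$ of stationary laws, whose $x$-marginals tend to $\mu$ as $\varepsilon\to0$ by (A2). The portmanteau theorem gives
$$\inf_{\nu\in\mathcal S_{\varepsilon,\delta}}\nu(|e|<s)\le\underline p_{\varepsilon,\delta}(s)\le\overline p_{\varepsilon,\delta}(s)\le\sup_{\nu\in\mathcal S_{\varepsilon,\delta}}\nu(|e|\le s). \tag{8}$$
By joint continuity, weak limits of stationary laws are stationary for the limiting parameters. Call a stationary law of the tangent filter *admissible* if its $x$-marginal is $\mu$.

## 4. Contraction of the tangent filter

In §§4–5, $r\ge n_0$. For $0<\delta<1$, set
$$c=\min\big(a,\tfrac13\log\beta\big),\qquad T=\lceil c^{-1}\log(1/\delta)\rceil,$$
$$U=\max_{0\le k\le T}\big(\log\|\Phi_{T,k}\|+c(T-k)\big)\ge0 .$$
Write $\mathbb P_{x,Z}$ for the law of the tangent filter started at $(x,Z)$.

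**Proposition 2.** For every $B$,
$$\lim_{h\to\infty}\limsup_{\delta\downarrow0}\int\sup_{|Z|\le B}\mathbb P_{x,Z}(U>h)\,\mu(dx)=0 .$$

The initial ensemble may be collapsed or misaligned. We wait for one inflation draw that outweighs all later ones, and then use Kalman's duality between filtering and control. Windows of length $\log(1/\delta)$ also appear in [14].

*Proof.* Condition on a two-sided stationary orbit. Put $d_k=\sum_{j\ge0}e^{-aj}D_{k+j}$, and fix $d$ with $\mathbb P(d_0\le d)>0$. Let $G\ge1$ be large and $\delta\le1/G$. Constants $C$ may depend on $B$ and $d$, but not on $G$ or $\delta$.

*Step 1: a good time.* Let $\tau$ be the first $k\ge k_1$ such that $d_k\le d$ and
$$|F_k^*\zeta|\ge G\delta|\zeta|\qquad\text{for all }\zeta\in(E_k^s)^\perp. \tag{9}$$

Given the past, the restriction of $F_k^*/\delta$ to the $n_0$-dimensional space $(E_k^s)^\perp$ is $M+\Xi_k^*$ with $M$ fixed. Since $r\ge n_0$, we can write $M=OS$, with $S\ge0$ and $O$ an isometry into $\mathbb R^r$. If the restriction of $\Xi_k^*$ is within distance 1 of $(G+1)O$, then (9) holds.

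That restriction is a nondegenerate Gaussian, and the isometries form a compact set. So (9) has conditional probability at least $\pi_k>0$, where $(\pi_k)$ is stationary and depends only on $G$ and the orbit. By the ergodic theorem, $\sum_k\pi_k1_{\{d_k\le d\}}=\infty$. Hence $\tau$ is finite, with a tail bound independent of $Z_0$ and $\delta$.

Consider the events
$$\sum_{j\ge1}e^{-aj}D_{\tau+j}|\Xi_{\tau+j}|\le\sqrt G,\qquad \tau\le k_2,\qquad \delta\sum_{k=1}^TD_k|\Xi_k|\le\frac1G. \tag{10}$$
The first fails with probability at most $d\,\mathbb E|\Xi_1|/\sqrt G$, since $\tau$ is a stopping time. The second is likely for large $k_2$. The third is likely for small $\delta$, since $\delta\le e^{-c(T-1)}$ and $D_k$ is tempered.

Choosing $G$, then $k_2$, then $\delta$, we make the failure probability arbitrarily small, even after taking the supremum over $Z_0$ and averaging over the orbit. We may assume $T\ge k_2$. On (10), Lemma 1 gives $|Z_k|,|F_k|\le C$ for $k\le T$, and the cap is inactive on $[\tau,T]$.

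*Step 2: an energy inequality.* Fix a unit vector $\xi_T$ and define, backwards in time,
$$u_k=K_k^*\xi_k,\qquad \zeta_k=\xi_k-H^*u_k,\qquad \xi_{k-1}=\beta A_k^*\zeta_k .$$
Thus $\xi_k=\beta^{T-k}\Phi_{T,k}^*\xi_T$. By (5), for $\tau\le k\le T$,
$$J_k^2:=|F_k^*\zeta_k|^2+\sum_{j=k}^T|u_j|^2=|Z_k^*\xi_k|^2+\sum_{j=k+1}^T|u_j|^2 .$$
We have $F_k^*\zeta_k=(\alpha/\beta)Z_{k-1}^*\xi_{k-1}+\delta\Xi_k^*\zeta_k$ and $\alpha\ge\beta$. Therefore $J_{k-1}\le J_k+\delta|\Xi_k||\zeta_k|$. With $J=J_\tau$,
$$J\le C+\delta\sum_{k=\tau+1}^T|\Xi_k||\zeta_k|. \tag{11}$$

*Step 3: closing the estimate.* Whenever $z_j=\beta A_jz_{j-1}$,
$$\langle\xi_j,z_j\rangle-\langle\xi_{j-1},z_{j-1}\rangle=\langle u_j,Hz_j\rangle. \tag{12}$$
Sum (12) from $k$ forwards to $T$ for solutions in $E^s$, and from $k$ backwards to $\tau$ for solutions in $E^{cu}$. Using (2) and $|u_j|\le J$, we obtain
$$|(\Pi_k^s)^*\xi_k|\le CD_k(1+J),\qquad |(\Pi_k^{cu})^*\xi_k|\le CD_k\big(J+e^{-a(k-\tau)}|\xi_\tau|\big). \tag{13}$$

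Since $D_\tau\le d$, the first bound gives $|(\Pi_\tau^s)^*\zeta_\tau|\le C(1+J)$. The range of $(\Pi_\tau^{cu})^*$ is $(E_\tau^s)^\perp$, so (9) gives
$$G\delta\,|(\Pi_\tau^{cu})^*\zeta_\tau|\le|F_\tau^*\zeta_\tau|+C|(\Pi^s_\tau)^*\zeta_\tau|\le C(1+J).$$
Hence $|\xi_\tau|\le C(1+J)/(G\delta)$, and (13) becomes
$$|\xi_k|+|\zeta_k|\le CD_k(1+J)\Big(1+\frac{e^{-a(k-\tau)}}{G\delta}\Big). \tag{14}$$
Insert this in (11) and use (10). We get $J\le C+C(1+J)/\sqrt G$. For large $G$, this gives $J\le C$.

Finally, $\delta^{-1}\le e^{cT}$, $a\ge c$ and $\beta\ge e^{3c}$. So (14) yields, for $\tau\le k\le T$,
$$e^{c(T-k)}\|\Phi_{T,k}\|\le Ce^{ck_2}\sup_{j\ge0}e^{-cj}D_{T-j}.$$
For $k<\tau$ we lose a further factor of at most $C^{k_2}$. The supremum is finite, and its law does not depend on $T$. ∎

By (7), $\|U\|_{L^2}\le C(T+|Z_0|)$. Splitting according to whether $U\le h$ and applying Cauchy–Schwarz, we deduce
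$$\int\sup_{|Z|\le B}\mathbb E_{x,Z}U\,\mu(dx)=o(T)\qquad(\delta\downarrow0). \tag{15}$$

## 5. Proof of Theorem 1

We first exclude errors of order 1, and then errors of size between $\varepsilon$ and 1. The logarithmic drift argument is in the spirit of stochastic persistence theory [3]. Put
$$t_k=\log(|m_k-x_k|+\varepsilon),\qquad X=\max(t_T-t_0,-cT).$$
We allow $\varepsilon=0$, and set $X=-cT$ if $t_0=-\infty$. By (7), for a deterministic start,
$$\|X\|_{L^2}\le C_2(T+|Z_0|), \tag{16}$$
with $C_2$ independent of $\varepsilon$ and $\delta$.

**Lemma 3.** There is $\delta_0>0$ such that each $\delta\in(0,\delta_0]$ admits $\rho,\kappa>0$ and a bounded continuous function $g$ with the following properties. First, $\mu(g)+\kappa\bar z<0$. Second, for every deterministic start with $\varepsilon/\rho\le e^{t_0}\le\rho$,
$$\mathbb EX\le g(x_0)+\kappa|Z_0| .$$

*Proof.* Choose $B$ with $(C_2+c)\bar z/B\le c/2$, and put
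$$\kappa=(C_2+c)(1+T/B),\qquad g(x)=1-cT+\sup_{|Z|\le B}\mathbb E_{x,Z}U .$$
The function $g$ is bounded and continuous, because $U$ is bounded in $L^2$ and is uniformly continuous in $x$ for bounded $Z$ and $\Xi$. By (15), $\mu(g)+\kappa\bar z\le-cT/2+o(T)$, which is negative for small $\delta$.

If $|Z_0|>B$, the drift bound follows from (16). If $t_0=-\infty$, it is trivial. Otherwise, couple the filter to the tangent filter from $(x_0,Z_0)$, using the same $\Xi_k$. For bounded noises, uniform continuity of $Df$ shows that their gains differ by $o(1)$ on $[0,T]$ as $\rho\to0$. Since $\varepsilon\le\rho e^{t_0}$,
$$m_T-x_T=\Phi_{T,0}(m_0-x_0)+o(e^{t_0}),$$
uniformly in the starting point. Thus $X\le U-cT+o(1)$ for bounded noises. By (16), the remaining noises contribute arbitrarily little to $\mathbb EX$. Take $\rho$ small. ∎

Fix $\delta\in(0,\delta_0]$.

**Proposition 4.** Every stationary law of the noise-free chain with $x$-marginal $\mu$ has $m=x$ almost surely.

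*Proof. Local attraction.* By Birkhoff's theorem for $f^T$, the averages of $g$ converge to a function with integral $\mu(g)$. So there are $\eta,h>0$ and a set $\mathcal Y$ with $\mu(\mathcal Y)>0$ such that
$$\sum_{j<n}g(f^{jT}x)\le h-(\kappa\bar z+3\eta)n\qquad(x\in\mathcal Y,\ n\ge0).$$

Start from $x_0\in\mathcal Y$ and $|Z_0|\le1$. Let $X_j$ be the variable $X$ for the block $[jT,(j+1)T]$, and let $M_n$ be the martingale part of $\sum_{j<n}X_j$. Its increments are uniformly bounded in $L^2$. Apply Doob's inequality on dyadic ranges of $n$, and the ergodic theorem to $S_{jT}$. After enlarging $h$ independently of the start, with probability at least $1/2$ we have
$$M_n\le h+\eta n,\qquad \kappa\sum_{j<n}|Z_{jT}|\le h+(\kappa\bar z+\eta)n\qquad\text{for all }n .$$
Suppose also that $|m_0-x_0|\le\rho_1:=\rho e^{-3h}$. On this event, induction with Lemma 3 gives $t_{nT}\le t_0+3h-\eta n$. So the error tends to zero along these times.

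*Accessibility.* Start anywhere. Since $\delta>0$ and $\Xi_k$ has full support, any finite sequence of values of $F_k$ is approximated with positive probability.

Choose $F_k=0$ until the first time that $z=\hat m_k-x_k$ satisfies $Hz\ne0$. At that time, choose $F_k$ with first column $\lambda z$ and all other columns zero. Then
$$m_k-x_k=\frac{z}{1+\lambda^2|Hz|^2},$$
which is arbitrarily small for large $\lambda$. Afterwards choose $F_k=0$ again. If $Hz$ always vanishes, the error tends to zero by (A3).

In either case, for every sufficiently large $k$, there is positive probability that $|m_k-x_k|<\rho_1$ and $|Z_k|<1$. For $\mu$-almost every $x_0$, we can choose such a $k$ with $x_k\in\mathcal Y$. Hence, with positive probability, the error tends to zero along the times $k+nT$.

*Recurrence.* The set $\{m=x\}$ is absorbing, so a stationary chain almost surely never enters it from outside. By Poincaré recurrence, on $\{m_0\ne x_0\}$ the error almost surely does not tend to zero along any progression $k+nT$. Therefore $\mathbb P(m_0\neq x_0)=0$. ∎

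### The first assertion of Theorem 1

Suppose it fails. By (8), there are $\varepsilon_i\to0$, laws $\nu_i\in\mathcal S_{\varepsilon_i,\delta}$ and $\pi>0$ such that $\nu_i(t_0\ge\log\varepsilon_i+i)\ge2\pi$. Tightness and Proposition 4 give $t_0\to-\infty$ in probability. So if $s_i\to\infty$ slowly enough, then for large $i$,
$$\nu_i\big(t_0\in[\log\varepsilon_i+2s_i,\,-2s_i]\big)\ge\pi .$$

Let $\psi$ equal 1 on this interval and decrease linearly to 0 over a distance $s_i$ on each side. Its primitive $\Psi$ is bounded and nondecreasing. Stationarity, Taylor's formula, (16) and Lemma 3 give, for large $i$,
$$
\begin{aligned}
0=\mathbb E[\Psi(t_T)-\Psi(t_0)]&\le\mathbb E[\psi(t_0)X]+\frac{\mathbb EX^2}{2s_i}\\
&\le\mathbb E\big[\psi(t_0)\big(g(x_0)+\kappa|Z_0|\big)\big]+o(1).
\end{aligned}\tag{17}
$$

If $\varphi$ is bounded, nondecreasing and $s_i^{-1}$-Lipschitz, then stationarity and (7) give
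$$\mathbb E|\varphi(t_1)-\varphi(t_0)|=2\,\mathbb E\big(\varphi(t_1)-\varphi(t_0)\big)^+\le C/s_i .$$
The function $\psi$ is a difference of two such functions, so $\mathbb E|\psi(t_1)-\psi(t_0)|\to0$. This has two consequences.

First, for fixed $n$,
$$\mathbb E[\psi(t_0)g(x_0)]=\mathbb E\Big[\psi(t_0)\,\frac1n\sum_{j<n}g(x_j)\Big]+o(1).$$
The law of $(x_0,\dots,x_{n-1})$ tends to that of a $\mu$-distributed orbit. Taking $n$ large and using the $L^1$ ergodic theorem, we get
$$\mathbb E[\psi(t_0)g(x_0)]=\mu(g)\,\mathbb E\psi(t_0)+o(1).$$

Second, by stationarity, Cauchy–Schwarz and (6),
$$
\begin{aligned}
\mathbb E[\psi(t_0)|Z_0|]&=\mathbb E[\psi(t_0)|Z_1|]+o(1)\\
&\le\theta\,\mathbb E[\psi(t_0)|Z_0|]+(1-\theta)\bar z\,\mathbb E\psi(t_0)+o(1).
\end{aligned}
$$
Thus $\mathbb E[\psi(t_0)|Z_0|]\le\bar z\,\mathbb E\psi(t_0)+o(1)$.

Now (17) gives $0\le\pi(\mu(g)+\kappa\bar z)+o(1)$, a contradiction.

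### Proof of (1)

We have shown that $|e|$ is bounded in probability as $\varepsilon\to0$. So the laws of $(x,Z,e)$ are tight, and their limit points are admissible. It remains to bound $e_0$ under admissible laws, uniformly as $\delta\downarrow0$.

Let $U_j$ be the variable $U$ for the block $[-(j+1)T,-jT]$. Since $|Z_k|\le S_k$, Proposition 2 shows that $U_0$ is bounded in probability as $\delta\downarrow0$. Also $\mathbb EU_0=o(T)$, by (15) and the $L^2$ bound on $U$. The maximal ergodic inequality gives
$$\mathbb P\big(U_1+\dots+U_n>cTn/2\text{ for some }n\big)\le\frac{2\,\mathbb EU_0}{cT}\to0 .$$

For $nT\le k\le(n+1)T$ we have $\log\|\Phi_{0,-k}\|\le-ck+U_0+\dots+U_n$. So outside the last event,
$$\Theta:=\sup_{k\ge0}e^{ck/2}\|\Phi_{0,-k}\|\le e^{U_0}.$$
Therefore, uniformly over admissible laws,
$$\lim_{h\to\infty}\limsup_{\delta\downarrow0}\mathbb P(\Theta>h)=0. \tag{18}$$

On $\{\Theta<\infty\}$, the term $\Phi_{0,-k}e_{-k}$ tends to zero in probability. Hence on this event
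$$e_0=\sum_{k\le0}\Phi_{0,k}\big(K_kv_k-(I-K_kH)w_k\big). \tag{19}$$
The terms in parentheses have uniformly bounded expected norm. Thus (8), (18) and (19) prove (1). ∎

## 6. Proof of Theorem 2

**Lemma 5.** Given $s$ and $\pi>0$, there is $s'$ with the following property. If $(\varepsilon_i,\delta_i)\to(0,\delta)$ and $\overline p_{\varepsilon_i,\delta_i}(s)>2\pi$, then the tangent filter with parameter $\delta$ has an admissible law with $\mathbb P(|e|\le s')\ge\pi$.

*Proof.* By (8), there are laws $\nu_i\in\mathcal S_{\varepsilon_i,\delta_i}$ with $\nu_i(|e|\le s)>2\pi$. Regard them as laws of $(x,Z,e)$. The one-step compactness property gives a compact set $\mathcal K$, depending only on $s$ and $\pi$, with $\nu_i(\mathcal K)\ge\pi$.

Embed the state space homeomorphically as a Borel subset of a compact metric space, and pass to a limit $\nu_i\to\bar\nu$. Let $\nu$ be the restriction of $\bar\nu$ to the state space. Then $\nu(\mathcal K)\ge\pi$.

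Let $\mathcal P_i$ and $\mathcal P$ be the transition kernels of the filters and the tangent filter. For continuous $\varphi\ge0$ on the compact space, Skorokhod's representation and Fatou's lemma give
$$\bar\nu(\varphi)=\lim\nu_i(\mathcal P_i\varphi)\ge\nu(\mathcal P\varphi).$$
So $\nu\mathcal P\le\nu$. The masses are equal, so $\nu\mathcal P=\nu$.

The same argument shows that the $x$-marginal of $\nu$ is at most $\mu$. It is invariant, so by ergodicity it is a multiple of $\mu$. Normalize $\nu$. ∎

The next lemma handles zero exponents. Its first use is in the spirit of Bougerol and Picard [7].

**Lemma 6.** Consider a jointly stationary sequence of finite-dimensional subspaces $\mathcal W_k\subset\mathcal H$, isomorphisms $G_k:\mathcal W_k\to\mathcal W_{k-1}$, and positive definite quadratic forms $q_k$ on $\mathcal W_k$. Suppose that $q_k\ge q_{k-1}\circ G_k$ and that $\|(G_{-j+1}\cdots G_0)^{-1}\|$ grows subexponentially. Then $q_k=q_{k-1}\circ G_k$ almost surely.

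*Proof.* The variables $\chi_k=\log\det q_k-\log\det(q_{k-1}\circ G_k)$ are stationary and nonnegative. Moreover,
$$\sum_{-j<k\le0}\chi_k=\log\det q_0-\log\det q_{-j}-2\log|\det(G_{-j+1}\cdots G_0)| .$$
The right side is at most $o(j)$ in probability. The ergodic theorem forces $\chi_0=0$. ∎

We use two further observations. First, under an admissible law, let $\mathcal G$ be generated by $(x_k,Z_k,\Xi_k)_{k\in\mathbb Z}$. The noises $(v_k,w_k)_{k>-j}$ are independent of $(\mathcal G,e_{-j})$. Also, the sum of a real Gaussian of variance $\sigma^2$ and an independent variable lies in $[-s,s]$ with probability at most $s/\sigma$.

Second, let $\delta=0$ and $V_k=\operatorname{range}Z_k$. Then
$$V_k=A_kV_{k-1},\qquad \operatorname{range}K_k\subset V_k,\qquad \operatorname{range}(\Phi_{j,k}-A_{j,k})\subset V_j. \tag{20}$$
The first two statements follow from the definitions, and the third follows by induction on $j$.

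### Part (a)

By Lemma 5, it suffices to show that no admissible law exists for $\delta=0$. Suppose one does. Let $\mathcal W_k=(E_k^s+V_k)^\perp$, which has dimension at least $n_0-r\ge1$.

The map $A_k^*$ sends $(E_k^s)^\perp$ bijectively onto $(E^s_{k-1})^\perp$. By (20), it also sends $\mathcal W_k$ onto $\mathcal W_{k-1}$. For $\xi\in(E_0^s)^\perp$ we have $|\xi|\le\|A_{-j,0}\Pi_0^{cu}\|\,|A_{0,-j}^*\xi|$, so the inverses grow subexponentially.

For $\xi\in\mathcal W_0$, (3) and (20) give
$$\langle\xi,e_0\rangle=\langle A_{0,-j}^*\xi,e_{-j}\rangle-\sum_{i=0}^{j-1}\langle A_{0,-i}^*\xi,w_{-i}\rangle .$$
Condition on $\mathcal G$. Since $e_0$ is finite, the Gaussian bound forces
$$q_0(\xi):=\sum_{i\ge0}|Q^{1/2}A_{0,-i}^*\xi|^2<\infty .$$
The time translates of this form satisfy $q_k(\xi)=q_{k-1}(A_k^*\xi)+\langle\xi,Q\xi\rangle$. As $Q$ is injective, this contradicts Lemma 6. ∎

### Part (b)

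Consider an admissible law with $\delta>0$, and put
$$\Sigma_j=\sum_{k\le j}\Phi_{j,k}K_kK_k^*\Phi_{j,k}^* .$$
Apply the Gaussian bound to the partial sums. It shows that $\Sigma_0$ is almost surely bounded and that
$$\mathbb P(|e_0|\le s'\mid\mathcal G)\le s'\|\Sigma_0\|^{-1/2}.$$
By Lemma 5, it suffices to prove that $\|\Sigma_0\|\to\infty$ in probability along any admissible laws with $\delta\downarrow0$.

*Step 1: $\Sigma_k$ is positive definite on $(E_k^s)^\perp$.* Let $\mathcal N_k=\ker\Sigma_k\cap(E_k^s)^\perp$. If $\xi\in\mathcal N_k$, then $K_k^*\xi=0$ and $A_k^*\xi\in\mathcal N_{k-1}$. The second condition defines a subspace of $(E_k^s)^\perp$ that has dimension $\dim\mathcal N_{k-1}$ and is independent of $\Xi_k$.

For a fixed $\xi\ne0$, the condition $K_k^*\xi=0$ means $HF_kF_k^*\xi=0$. Since $H\ne0$, this is a nontrivial polynomial equation in finitely many nondegenerate Gaussian coordinates, so it has probability zero. Hence $\dim\mathcal N_k\le\max(\dim\mathcal N_{k-1}-1,0)$, and $\mathcal N_k=\{0\}$ almost surely.

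*Step 2: a Cramér–Rao inequality.* Fix $\xi$. For $k\le0$, put $\xi_k=\Phi_{0,k}^*\xi$ and $u_k=K_k^*\xi_k$. Then
$$J^2:=\langle\xi,\Sigma_0\xi\rangle=\sum_{i\le0}|u_i|^2\ge\langle\xi_k,\Sigma_k\xi_k\rangle .$$
Identity (12) now holds for solutions of $z_j=A_jz_{j-1}$. As in (13), it gives $|(\Pi^s_k)^*\xi_k|\le CD_k(|\xi|+J)$. Step 1 then bounds the other component, so $|\xi_k|\le D'_k(|\xi|+J)$ for a finite stationary sequence $D_k'$. By recurrence, $\xi_k$ is bounded along a sequence $k\to-\infty$.

For $z\in E_0^u$, sum (12) with $z_k=A_{k,0}z$, which tends to zero. This gives $\langle\xi,z\rangle=\sum_{k\le0}\langle u_k,Hz_k\rangle$. Hence
$$\langle\xi,z\rangle^2\le\langle\xi,\Sigma_0\xi\rangle\,\mathcal I_1(z).$$
Since $\Sigma_j\ge\Phi_{j,0}\Sigma_0\Phi_{j,0}^*$, we conclude that
$$\|\Sigma_j\|\ge|\Phi_{j,0}z|^2/\mathcal I_1(z)\qquad(0\neq z\in E_0^u). \tag{21}$$

*Step 3: an uncorrected direction.* Let $\Phi^0$ be the propagator obtained from the same $(x_0,Z_0)$ with $\delta=0$. By (20) and $r<n_+$, some unit vector $z\in E_0^u$ satisfies $\Phi^0_{j,0}z=A_{j,0}z$.

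For fixed $j$, $\|\Phi_{j,0}-\Phi_{j,0}^0\|\to0$ in probability as $\delta\downarrow0$. The least singular value of $A_{j,0}$ on $E^u_0$ tends to infinity with $j$. Also, $\Sigma_j$ has the same law as $\Sigma_0$. Letting $\delta\downarrow0$ and then $j\to\infty$ in (21) completes the proof. ∎

## 7. Proof of Theorem 3

By §5 and compactness, the laws in question are tight, and every limit law is admissible with $\delta=0$. The variable $\Theta$ is a lower semicontinuous function of the path, so (18) gives $\Theta<\infty$ almost surely. Thus (19) holds. By Lemma 1, the cap is never active.

### Part (a)

Iterating $Z_k=\alpha A_kZ_{k-1}W_k$ gives
$$|\Pi_0^sZ_0|\le\alpha^j\|A_{0,-j}\Pi_{-j}^s\|\,|Z_{-j}| .$$
The right side tends to zero in probability, because $\log\alpha<-\lambda_s$. So $V_0\subset E_0^{cu}$.

If $\dim V_0<n_0$, then (20) gives, for each $j$, a unit vector $z\in E_{-j}^{cu}$ with $A_{0,-j}z=\Phi_{0,-j}z$. The right side is exponentially small in $j$. This contradicts the subexponential growth of $\|A_{-j,0}\Pi_0^{cu}\|$. Hence $V_0=E_0^{cu}$.

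All gains therefore take values in $E^{cu}$, and (3) gives
$$\Pi^\perp e_0=\Pi^\perp A_{0,-j}e_{-j}-\sum_{i=0}^{j-1}\Pi^\perp A_{0,-i}w_{-i}.$$
Since $\Pi^\perp A_{0,-j}=\Pi^\perp A_{0,-j}\Pi_{-j}^s$ decays exponentially, the formula follows. ∎

### Part (b)

By (19), the conditional law of $e_0$ given $\mathcal G$ is $\mathcal N(0,\Sigma_0)$. Iterating (5) and using $\alpha\ge1$ gives $\Sigma_0\le Z_0Z_0^*$.

For $\sigma_0\in\mathbb R^r$, define $\sigma_{k-1}=W_k\sigma_k$. By part (a), $Z_{-j}\sigma_{-j}=\alpha^{-j}A_{-j,0}Z_0\sigma_0$. Summing (4) gives $\mathcal I_\alpha(Z_0\sigma_0)\le|\sigma_0|^2$. Thus
$$\Sigma_0\le Z_0Z_0^*\le P_\alpha,$$
where $P_\alpha$ is the inverse of $\mathcal I_\alpha$ on $E_0^{cu}$. (Compare the linear formulas in [6].)

Anderson's inequality [1] says that a centred Gaussian gives a centred ball at least as much mass as any translate of that ball. It implies
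$$\mathbb P(|e_0|<s)\ge\mathbb E\big[\mathcal N(0,P_\alpha)\{|z|<s\}\big]. \tag{22}$$

We next show that $\mathcal I_1$ is finite only on $E^u$. Let $q_k$ be the time-$k$ translate of $\mathcal I_1$, and let $\mathcal W_k=\{z\in E_k^c:q_k(z)<\infty\}$. Then
$$q_k(z)=q_{k-1}(A_{k-1,k}z)+|Hz|^2 .$$
All exponents on $E^c$ are zero, so Lemma 6 applies. It shows that $H$ vanishes on every $\mathcal W_k$. Hence $q_k$ vanishes there, and $\mathcal W_k=\{0\}$.

Finally,
$$\langle\xi,P_\alpha\xi\rangle=\max_{z\in E_0^{cu}}\big(2\langle\xi,z\rangle-\mathcal I_\alpha(z)\big).$$
As $\alpha\downarrow1$, $\mathcal I_\alpha$ increases to $\mathcal I_1$ and the maximizers stay bounded. Therefore $P_\alpha\downarrow P_*$. Centred Gaussians give no mass to spheres of positive radius, so (8), (22) and dominated convergence prove (b). ∎

### Part (c)

We apply the Hájek–Le Cam argument on an unstable manifold. If $n_+=0$, then $p_{\rm opt}=1$ and there is nothing to prove. By stationarity, it suffices to bound estimators of $x_0$ that know all $(y_j)_{j\le0}$.

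An SRB measure has a measurable partition into pieces of local unstable manifolds, with absolutely continuous conditional measures [13]. Each such manifold has a $C^1$ parametrization $\phi$, tangent to $E^u$ almost everywhere, such that $\|D(f^{-j}\circ\phi)\|$ decays exponentially and uniformly.

Reveal the partition element to the estimator. Then $x_0=\phi(\sigma)$, where $\sigma\in\mathbb R^{n_+}$ has a density. After subtracting a known reference orbit, the data are $\Lambda(\sigma)$ plus white noise of size $\varepsilon$, where
$$\Lambda(\sigma)=\big(Hf^{-j}\phi(\sigma)-Hf^{-j}\phi(\sigma_*)\big)_{j\ge0}.$$
The map $\Lambda$ is $C^1$ into the square-summable sequences, and $|D\Lambda(\sigma)z|^2=\mathcal I_1(D\phi(\sigma)z)$ almost surely. In particular, $\sigma$ lies almost surely in the open set where $D\Lambda$ is injective.

Fix $M$. Up to an arbitrarily small error in total variation as $\varepsilon\to0$, we may take the density of $\sigma$ to be constant on grid cubes of side $M\varepsilon$, inside a fixed compact subset of that open set. Reveal the cube as well.

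Now linearize $\phi$ and $\Lambda$ at the centre of the cube. Uniformly over cubes, this changes the target by $o(\varepsilon)$ and the law of the data by $o(1)$ in total variation.

In the linearized problem, the posterior of $x_0/\varepsilon$ is a Gaussian with covariance $D\phi\,(D\Lambda^*D\Lambda)^{-1}D\phi^*$, conditioned on the image of a cube of side $M$. The mean total variation cost of removing this conditioning tends to zero as $M\to\infty$, uniformly over the compact set. The covariance is continuous in $\sigma$ and equals $P_*$ almost surely.

Let $\varepsilon\to0$ and then $M\to\infty$. Anderson's inequality bounds the upper limit of the success probability, given the partition element, by the conditional mean of $\mathcal N(0,P_*)\{|z|\le s\}$. Integrating over the partition with the reverse Fatou lemma proves (c). ∎
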